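# Dirichlet mixtures of normals are efficient at every error density with finite Fisher information

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stone, Beran and Bickel showed that a centre of symmetry, or a vector of regression coefficients, can be estimated as well when the error density is unknown as when it is known. Their only regularity assumption on the density is finite Fisher information. We prove that the standard nonparametric Bayesian procedure has the same property. Give the error density the usual conjugate Dirichlet process mixture of normals, and give the coefficients a regular prior with bounded support. Then the Bernstein–von Mises theorem holds, with the known-density variance, at every error density with finite Fisher information. Priors with unbounded support are allowed if the errors have a logarithmic moment. The errors may be multivariate, and for centred designs they need not be symmetric. The proof rests on the fact that the marginal likelihood is almost superharmonic as a function of the data.

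## 1. Introduction

### 1.1 The result

We observe
$$Y_i=z_i\beta+\varepsilon_i\in\mathbb R^d,\qquad i=1,\dots,n,$$
where $\beta\in\mathbb R^p$ and the $\varepsilon_i$ are i.i.d. with unknown density $f$. The dimensions $d,p$ are fixed. The $z_i$ are nonrandom $d\times p$ matrices, which may depend on $n$, and
$$\|z_i\|\le L,\qquad \liminf_n\lambda_{\min}\Big(n^{-1}\sum_i z_i^\top z_i\Big)>0 .$$
We treat two cases together.

* **(S)** The density is symmetric: $f(x)=f(-x)$. The symmetric location problem is the case $d=p=1$, $z_i=1$.
* **(A)** The density is arbitrary and the design is centred: $\sum_i z_i=0$. The intercept is absorbed into $f$.

Let $\phi_\Sigma$ be the $N(0,\Sigma)$ density. For $\vartheta=(\mu,\Sigma)$ put
$$k_\vartheta(x)=\tfrac12\{\phi_\Sigma(x-\mu)+\phi_\Sigma(x+\mu)\}\ \text{ in case (S)},\qquad k_\vartheta(x)=\phi_\Sigma(x-\mu)\ \text{ in case (A)}.$$
The prior $\Pi$ on $f$ is the Dirichlet process mixture
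$$f=\int k_\vartheta\,dF(\vartheta),\qquad F\sim \mathrm{DP}(\alpha G). \tag{1}$$
Under $G$, $\Sigma$ is inverse Wishart$(\nu,\Psi)$ and $\mu\mid\Sigma\sim N(\mu_0,\Sigma/\lambda)$. The hyperparameters $\alpha,\lambda>0$, $\nu>d-1$, $\Psi\succ0$ and $\mu_0$ are arbitrary and fixed. For $d=1$ this is the prior of Escobar and West [11], symmetrized in case (S). Independently, $\beta$ has a proper prior $\pi$ with a positive continuous density near the true value $\beta_0$.

The true density $f_0$ has *finite Fisher information* if $\sqrt{f_0}\in H^1(\mathbb R^d)$. Then $f_0\in W^{1,1}$, and $\nabla f_0=sf_0$ for a score $s\in L^2(f_0)$ with mean zero. The matrix $I_0=\int ss^\top f_0$ is positive definite, since a density cannot be constant along a direction. Put
$$J_n=\frac1n\sum_i z_i^\top I_0z_i,\qquad W_n=-\frac1{\sqrt n}\sum_i z_i^\top s(\varepsilon_i).$$
These are the information and the normalized score in the parametric model where $f_0$ is known.

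**Theorem 1.** *In case (S) or (A), let $f_0$ have finite Fisher information. Suppose that $\pi$ has bounded support, or that $E\log(2+|\varepsilon_1|)<\infty$. Then under the prior (1),*
$$\big\|\Pi\big(\sqrt n(\beta-\beta_0)\in\cdot\mid Y\big)-N(J_n^{-1}W_n,\,J_n^{-1})\big\|_{TV}\to0\quad\text{in probability.} \tag{2}$$
*If also $\int|\beta|\,d\pi<\infty$, the posterior mean $\hat\beta_n$ satisfies*
$$\sqrt n(\hat\beta_n-\beta_0)=J_n^{-1}W_n+o_P(1). \tag{3}$$

By Lindeberg's theorem, $J_n^{-1/2}W_n$ converges in law to $N(0,I)$. So the posterior mean attains the known-density efficiency bound, and equal-tailed credible intervals are asymptotically exact, efficient confidence intervals.

The prior does not depend on $n$, on the data or on $f_0$. The theorem covers Laplace and Cauchy errors, and skewed errors such as gamma laws with shape above 2. It covers every smooth compactly supported density, including those in the counterexample of Diaconis and Freedman [10].

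With $d>1$ it covers balanced random-intercept models $\varepsilon_i=b_i\mathbf 1+e_i$, where $b_i$ and $e_i$ are independent and (1) is the prior on the density of $\varepsilon_i$. Only $e_i$ needs finite information, because convolution does not increase it.

### 1.2 Previous results

The question of adaptation goes back to Stein [19]. Stone [21] and Beran [2] constructed location estimators that are efficient at every symmetric density with finite information. Bickel [3] treated regression. On the Bayesian side, Diaconis and Freedman [10] showed that a natural prior on the error law can make the posterior inconsistent.

The best Bernstein–von Mises theorems I know for Dirichlet mixture priors on the error density are the following. All of them assume symmetry.

* Chae [7] treats location, regression and random-intercept models. The true density must itself be a normal mixture, with means in $[-M,M]$ and scales in $[\sigma_1,\sigma_2]\subset(0,\infty)$. The prior is confined to the same set.
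* Chae, Kim and Kleijn [8] give a general theorem, which also covers series priors. It requires the scores of the densities near $f_0$ to satisfy a uniform Lipschitz bound and a Donsker-type condition.
* Chae, Lin and Dunson [9] treat sparse high-dimensional regression, again for normal mixtures with compactly supported mixing distribution.
* Lee, Chae and Lin [14] remove the assumption that $f_0$ is a mixture. Among other conditions, $f_0$ must be positive and locally Hölder, with tails $O(e^{-b|x|^\tau})$, and three derivatives of $\log f_0$ must grow at most polynomially. Their prior is truncated in a way that depends on $n$.

General semiparametric theorems are given in [4, 5, 6, 17]. Franssen, Nguyen and van der Vaart [12] treat frailty and errors-in-variables models, in which the truth is a mixture of the given kernel.

For fixed $p$, Theorem 1 replaces the smoothness, positivity and light-tail assumptions by the one condition needed to write down the limit in (2). It also removes symmetry for centred designs. Unlike [9, 14], we do not let $p$ grow. I do not know whether the alternative "bounded support or logarithmic moment" can be dropped. It is used only to exclude very distant values of $\beta$.

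### 1.3 A general principle

Theorem 1 follows from a result about arbitrary priors. Let $\Pi$ be any prior on densities, concentrated on symmetric densities in case (S). Define the marginal likelihood and the predictive density by
$$m_n(x)=\int\prod_{i=1}^n f(x_i)\,d\Pi(f),\qquad \hat p(y\mid x)=\frac{m_{n+1}(x,y)}{m_n(x)} .$$
Let $R^\beta=(Y_i-z_i\beta)_{i\le n}$, and let $R^\beta_{-i}$ omit the $i$th residual. The posterior of $\beta$ is proportional to $m_n(R^\beta)\,\pi(d\beta)$. Write $\Delta$ for the Laplacian on $\mathbb R^{nd}$.

**Theorem 2.** *In case (S) or (A), let $f_0$ have finite Fisher information, and let every $m_n$ be positive and $C^2$. Suppose that the following hold for some $\eta_n\to0$ with $\eta_n\sqrt n\to\infty$.*

* **(H1)** *The functions $\rho_n=(\Delta m_n)_+/(nm_n)$ are uniformly bounded, and $\sup_{|\beta-\beta_0|\le\eta_n}\rho_n(R^\beta)=o_P(1)$.*
* **(H2)** $\max_iE\sup_{|\beta-\beta_0|\le\eta_n}\|\hat p(\cdot\mid R^\beta_{-i})-f_0\|_1\to0$.
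* **(H3)** $\Pi(|\beta-\beta_0|>\eta_n\mid Y)=o_P(1)$.

*Then (2) holds. If also $\sqrt n\int_{|\beta-\beta_0|>\eta_n}|\beta-\beta_0|\,\Pi(d\beta\mid Y)=o_P(1)$, then (3) holds.*

Conditions (H2) and (H3) are consistency statements with no rate. Condition (H1) says that $m_n$ is almost superharmonic. Thus, for such priors, consistency implies efficiency. No Donsker condition or contraction rate for $f$ is needed.

The proof adapts several classical ideas. The integration by parts in Step 1 is the one behind Stein's work on superharmonic marginals [20]. Combining a fractional power of a supersolution with Sobolev's inequality comes from Moser [16]. The use of sign symmetry to control an estimated score is familiar from adaptive estimation [3, 21]. The consistency proofs build on the testing arguments of Schwartz [18] and Barron [1], with sets of the kind used by Yatracos [22].

**Conventions.** Translating $\pi$, we take $\beta_0=0$, so that $R_i^\beta=\varepsilon_i-z_i\beta$. The symbols $P$ and $E$ refer to the true distribution. The positive constants $c,C$ do not depend on $n$ and may change from line to line.

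## 2. Proof of Theorem 2

Fix $\kappa$ with $2p/(2p+1)<\kappa<1$, and put $q=1+1/p$. Then $1<2/\kappa-1<q$.

Let $H_n=\{h\in\mathbb R^p:|h|\le\eta_n\sqrt n\}$ and $R_h=R^{h/\sqrt n}$. Integrals in $h$ are over $H_n$ unless stated otherwise. Define
$$N(\varepsilon)=\int(1+|h|^2)\,m_n(R_h)^\kappa\,dh,\qquad w(h)=\frac{m_n(R_h)^\kappa}{N(\varepsilon)},\qquad \omega(dh)=(1+|h|^2)\,w(h)\,dh .$$
Then $\omega$ is a random probability measure. We shall show that $w$ nearly solves the differential equation of a Gaussian function:
$$e_n:=\int(1+|h|)\,\big|\nabla w-\kappa(W_n-J_nh)w\big|\,dh=o_P(1). \tag{4}$$

### Step 1. An energy inequality

Define three vectors in $(\mathbb R^d)^n$:
$$a(h)=(\nabla\log m_n)(R_h),\qquad b=\int a\,d\omega,\qquad \mathbf s=(s(\varepsilon_i))_{i\le n}.$$
Differentiating $N$ with respect to $\varepsilon$ gives $\nabla\log N=\kappa b$ and
$$\frac{\Delta N}{N}=\int\Big\{\kappa\frac{\Delta m_n}{m_n}(R_h)-\kappa(1-\kappa)|a|^2\Big\}\,d\omega .$$
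Also $\Delta N/N=\kappa\operatorname{div}b+\kappa^2|b|^2$. Hence
$$(1-\kappa)\int|a|^2d\omega+\kappa|b|^2+\operatorname{div}b\le n\bar\rho,\qquad \bar\rho:=\int\rho_n(R_h)\,d\omega .$$
By (H1), $E\bar\rho\to0$.

Let $\chi$ be a smooth compactly supported function of $\varepsilon$ with values in $[0,1]$. Multiply the inequality by $\chi^2$, take expectations and integrate by parts:
$$E\chi^2\Big\{(1-\kappa)\int|a|^2d\omega+\kappa|b|^2\Big\}\le nE\bar\rho+E\big[\chi b\cdot(\chi\mathbf s+2\nabla\chi)\big].$$
Let $\chi\uparrow1$ with $\|\nabla\chi\|_\infty\to0$. By Cauchy–Schwarz the left side stays bounded, so $E|b|^2<\infty$. In the limit,
$$(1-\kappa)E\int|a|^2d\omega+\kappa E|b|^2\le E[b\cdot\mathbf s]+o(n).$$
Since $\int a\,d\omega=b$, completing the squares gives
$$(1-\kappa)E\int|a-\mathbf s|^2d\omega+\kappa E|b-\mathbf s|^2\le E[(\mathbf s-b)\cdot\mathbf s]+o(n). \tag{5}$$
As $E|\mathbf s|^2=n\operatorname{tr}I_0$, it follows that $E|b-\mathbf s|^2\le Cn$.

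### Step 2. The gradient of the marginal likelihood estimates the score

We show that the right side of (5) is $o(n)$. Because $E|b-\mathbf s|^2\le Cn$ and $C_c^\infty$ is dense in $L^2(f_0)$, it suffices to prove
$$\frac1n\sum_iE\big[(b_i-s(\varepsilon_i))\cdot g(\varepsilon_i)\big]\to0\qquad\text{for each } g\in C_c^\infty(\mathbb R^d;\mathbb R^d). \tag{6}$$

Let $\omega_{-i}$ be the probability measure on $H_n$ proportional to $(1+|h|^2)\,m_{n-1}(R_{h,-i})^\kappa\,dh$. Define a positive $C^2$ function $\Gamma_i$ by
$$\Gamma_i(x)^\kappa=\int\hat p\big(x-z_ih/\sqrt n\mid R_{h,-i}\big)^\kappa\,\omega_{-i}(dh).$$
This function does not depend on $\varepsilon_i$. Moreover $N$ is $\Gamma_i(\varepsilon_i)^\kappa$ times a factor free of $\varepsilon_i$, so $b_i=\nabla\log\Gamma_i(\varepsilon_i)$.

Minkowski's inequality and $|u^\kappa-v^\kappa|\le|u-v|^\kappa$ give
$$\int_{\mathbb R^d}|\Gamma_i^\kappa-f_0^\kappa|^{1/\kappa}\le\sup_{h\in H_n}\big\|\hat p(\cdot-z_ih/\sqrt n\mid R_{h,-i})-f_0\big\|_1 .$$
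By (H2) and continuity of translation in $L^1$, the mean of the right side tends to zero uniformly in $i$. Therefore $y_i:=\log(\Gamma_i/f_0)(\varepsilon_i)\to0$ in probability, uniformly in $i$.

Take $\xi\in C_c^\infty(\mathbb R)$ with $\xi(0)=0$ and $\xi'(0)=1$. The map $(u,v)\mapsto u\,\xi(\log(v/u))$, set to zero for $u\le0$, is $C^1$ with bounded gradient on $\mathbb R\times(0,\infty)$. With $y=\log(\Gamma_i/f_0)$, the Sobolev chain rule gives
$$\nabla\{f_0\,\xi(y)\}=f_0\{\xi(y)s+\xi'(y)(\nabla\log\Gamma_i-s)\}.$$
Integrate this against $g$, conditionally on the other errors. With $s$ and $g$ evaluated at $\varepsilon_i$, we obtain
$$E[(b_i-s)\cdot g]=E[(1-\xi'(y_i))(b_i-s)\cdot g]-E[\xi(y_i)(s\cdot g+\operatorname{div}g)].$$
Both $1-\xi'(y_i)$ and $\xi(y_i)$ tend to zero in $L^2$, uniformly in $i$. Averaging over $i$ and applying Cauchy–Schwarz proves (6). Hence
$$E\int|a-\mathbf s|^2\,d\omega=o(n). \tag{7}$$

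### Step 3. Separating a smooth part

Choose $g_n\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ with $g_n\to s$ in $L^2(f_0)$. In case (S), take $g_n$ odd. Let the convergence be so slow that $D_n=\|Dg_n\|_\infty+\|D^2g_n\|_\infty$ satisfies $D_n\eta_n\to0$. Then also $D_n/\sqrt n\to0$. Define
$$v_i(x)=\nabla_i\log m_n(x)-g_n(x_i),\qquad v=(v_i)_{i\le n}.$$
On $H_n$ we have $|g_n(R_{h,i})-g_n(\varepsilon_i)|\le LD_n\eta_n$. So (7) gives
$$E\int|v(R_h)|^2\,d\omega=o(n). \tag{8}$$

The vector $n^{-1/2}\sum_i z_i^\top(g_n-s)(\varepsilon_i)$ has mean zero, by oddness in case (S) and by centring in case (A). Its variance tends to zero.

Next, $E\,Dg_n(\varepsilon_1)=-\int g_ns^\top f_0\to-I_0$. By Chebyshev's inequality, $n^{-1}\sum_i z_i^\top Dg_n(\varepsilon_i)z_i=-J_n+o_P(1)$.

Now $\nabla\log w=-\kappa n^{-1/2}\sum_i z_i^\top a_i$. A Taylor expansion of $g_n$ therefore yields
$$\kappa^{-1}\nabla\log w(h)=W_n-J_nh-\frac1{\sqrt n}\sum_i z_i^\top v_i(R_h)+r_n(h),\qquad \sup_{H_n}\frac{|r_n(h)|}{1+|h|}=o_P(1). \tag{9}$$

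### Step 4. Cancellation in the rough part

Put $Z(h)=|\sum_i z_i^\top v_i(R_h)|^2/|v(R_h)|^2$, with $0/0=0$.

**Lemma 3.** *There are constants $c_0,C_0>0$ such that $Ee^{c_0Z(h)}\le C_0e^{C_0|h|^2}$ for all $n$ and $h$.*

*Proof.* We split the residuals into independent blocks $U_k$, on each of which an involution $\iota$ acts.

In case (S), a block is one residual and $\iota$ changes its sign. Changing the sign of $x_i$ changes the sign of $v_i(x)$ and leaves the other $v_j(x)$ unchanged.

In case (A), centring gives
$$\sum_i z_i^\top v_i=\frac1n\sum_{r=1}^n\ \sum_{i<j,\ i+j\equiv r\ (\mathrm{mod}\ n)}(z_i-z_j)^\top(v_i-v_j).$$
By convexity, it suffices to prove the bound with one inner sum in place of $\sum_i z_i^\top v_i$. The pairs in an inner sum are disjoint. Take these pairs of residuals as the blocks, and let $\iota$ swap the two entries. Since $m_n$ is exchangeable, swapping $x_i$ and $x_j$ swaps $v_i$ and $v_j$ and leaves the other components unchanged.

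In either case, condition on the unordered sets $\{U_k,\iota U_k\}$ and on any residuals outside the blocks. Choose a measurable representative $u_k$ of each set. Put $S_k=1$ if $U_k=u_k$, and $S_k=-1$ otherwise. Under this conditioning $|v|$ is fixed. The sum in question is $\sum_kS_kc_k$, for fixed vectors $c_k\in\mathbb R^p$ with $\sum_k|c_k|^2\le8L^2|v|^2$.

If $q_k$ is the density of $U_k$, the $S_k$ are conditionally independent with means
$$t_k=\frac{q_k(u_k)-q_k(\iota u_k)}{q_k(u_k)+q_k(\iota u_k)} .$$
The $t_k$ are themselves independent, and
$$Et_k^2=\frac12\int\frac{(q_k-q_k\circ\iota)^2}{q_k+q_k\circ\iota}\le\big\|\sqrt{q_k}-\sqrt{q_k\circ\iota}\big\|_2^2\le\frac{C|h|^2}{n}.$$
For the last inequality, note that $\|\sqrt{f_0}(\cdot+u)-\sqrt{f_0}\|_2\le C|u|$. Hence $\sqrt{q_k}$ is within $C|h|/\sqrt n$ of the $\iota$-invariant function $\sqrt{f_0}$ in case (S), or $\sqrt{f_0}\otimes\sqrt{f_0}$ in case (A).

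Since $t_k^2\le1$, we get $E\exp(\sum_k t_k^2)\le\prod_k(1+2Et_k^2)\le e^{C|h|^2}$. Finally,
$$\frac{|\sum_k S_kc_k|^2}{|v|^2}\le\frac{2|\sum_k(S_k-t_k)c_k|^2}{|v|^2}+16L^2\sum_k t_k^2 .$$
By Hoeffding's inequality in each of the $p$ coordinates, a small constant multiple of the first term has a bounded conditional exponential moment. This proves the lemma. ∎

### Step 5. Proof of (4)

By (8), (9) and Cauchy–Schwarz,
$$e_n\le o_P(1)+o_P(1)\Big(\int wZ\,dh\Big)^{1/2}. \tag{10}$$
Let $w_0(h)=e^{-(C_0+1)|h|^2}$. Apply $xy\le x\log x+e^y$ with $x=w/w_0$ and $y=c_0Z$:
$$c_0\int wZ\le\int w\log w+(C_0+1)\int|h|^2w+\int w_0e^{c_0Z}.$$
The second term is at most $C_0+1$. The third has bounded mean by Lemma 3.

For the first term we use Sobolev's inequality
$$\|w\|_{L^q(H_n)}\le C\big(\|w\|_{L^1(H_n)}+\|\nabla w\|_{L^1(H_n)}\big), \tag{11}$$
whose constant is uniform over balls of radius at least 1. Since $\int w\le1$, Jensen's inequality and (11) give
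$$\int w\log w\le p\int w\log(1+w^{1/p})\le p\log\Big(1+\int w^q\Big)\le C\log\Big(2+\int|\nabla w|\Big).$$
Also $\int|\nabla w|\le e_n+|W_n|+C$, and $W_n=O_P(1)$. Thus (10) becomes
$$e_n\le o_P(1)\{1+\log(2+e_n)\}^{1/2}.$$
As $e_n$ is finite, this proves (4).

### Step 6. Solving the approximate equation

**Lemma 4.** *Let $w_n\ge0$ be nonrandom $C^1$ functions on $H_n$ with $\int(1+|h|^2)w_n=1$. Let $W_n$ be nonrandom and bounded, and suppose that the corresponding quantity $e_n$ in (4) tends to zero. Extend $w_n$ by zero outside $H_n$. Then the difference between $w_n^{1/\kappa}/\int w_n^{1/\kappa}$ and the $N(J_n^{-1}W_n,J_n^{-1})$ density tends to zero in $L^1(\mathbb R^p,(1+|h|)\,dh)$.*

*Proof.* We may pass to subsequences. Assume that $W_n\to W$ and $J_n\to J\succ0$.

The integrals $\int_{H_n}|\nabla w_n|$ are bounded. By Rellich's theorem and the bound on second moments, we may assume $w_n\to w_\infty$ in $L^1(\mathbb R^p)$. The limit satisfies $\nabla w_\infty=\kappa(W-Jh)w_\infty$ in the sense of distributions. Hence
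$$w_\infty(h)=A\exp\{\kappa(h^\top W-h^\top Jh/2)\}$$
for some $A\ge0$.

By the divergence theorem on the ball $H_n$,
$$0\le\int\operatorname{div}(hw_n)=p\int w_n+\kappa\int h^\top(W_n-J_nh)w_n+o(1).$$
If $A=0$, then $\int w_n\to0$, $\int|h|w_n\to0$ and $\int|h|^2w_n\to1$. This contradicts the last display, so $A>0$.

By (11), $w_n$ is bounded in $L^q$. By interpolation, $w_n\to w_\infty$ in $L^{2/\kappa-1}$. Therefore, integrating over $\mathbb R^p$,
$$\int(1+|h|)|w_n-w_\infty|^{1/\kappa}\le\Big(\int(1+|h|)^2|w_n-w_\infty|\Big)^{1/2}\Big(\int|w_n-w_\infty|^{2/\kappa-1}\Big)^{1/2}\to0 .$$
It follows that $w_n^{1/\kappa}\to w_\infty^{1/\kappa}$ in $L^1((1+|h|)\,dh)$. Normalizing proves the lemma. ∎

Lemma 4 holds for every admissible sequence. So for all $M,\delta>0$ there is $\gamma>0$ such that the distance in its conclusion is at most $\delta$ whenever $|W_n|\le M$, $e_n\le\gamma$ and $n\ge1/\gamma$. By (4), the conclusion holds in probability for our random $w$.

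The posterior of $h=\sqrt n\beta$, conditioned on $H_n$, has density proportional to $w(h)^{1/\kappa}\pi(h/\sqrt n)$. The ratio $\pi(h/\sqrt n)/\pi(0)$ tends to 1 uniformly on $H_n$. Together with (H3), this gives (2). The weight $1+|h|$ and the additional assumption of Theorem 2 give (3). ∎

## 3. The Dirichlet mixture

We now verify (H1)–(H3) for the prior (1). Since $f_0$ may have arbitrarily heavy tails, we cannot assume that it lies in the Kullback–Leibler support of the prior. Inequality (13) below replaces that assumption.

Let $Q$ denote probability and expectation in the prior model. In this model $F\sim\mathrm{DP}(\alpha G)$, the $\vartheta_i$ are i.i.d. from $F$, and the $X_i$ are conditionally independent with densities $k_{\vartheta_i}$. In case (S), we generate $X_i$ by multiplying a normal vector by an independent random sign. Ties among $\vartheta_1,\dots,\vartheta_n$ partition the indices into $K$ clusters.

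For $T\subset\{1,\dots,n\}$, write $m(x_T)=m_{|T|}(x_T)$, with $m_0=1$.

We use the Pólya urn description of the $\vartheta_i$ and the standard partition formula [13, 15]:
$$m_n(x)=\frac1{\alpha^{(n)}}\sum_{\mathcal P}\ \prod_{S\in\mathcal P}\alpha\,(|S|-1)!\,M(x_S),\qquad M(x_S)=\int\prod_{i\in S}k_\vartheta(x_i)\,dG(\vartheta). \tag{12}$$
Here $\mathcal P$ ranges over partitions and $\alpha^{(n)}=\alpha(\alpha+1)\cdots(\alpha+n-1)$. The terms of the sum are proportional to the posterior probabilities of the partitions.

In case (A), conjugacy gives, for $|S|=k$,
$$M(x_S)=\mathrm{const}_k\cdot\det(A_S)^{-(\nu+k)/2},\qquad A_S=\Psi+\mathsf X^\top\mathsf P\mathsf X .$$
Here $\mathsf X$ has rows $(x_i-\mu_0)^\top$, and $\mathsf P=I-\mathbf 1\mathbf 1^\top/(k+\lambda)$ satisfies $0\preceq\mathsf P\preceq I$. Given the partition and the data, the cluster covariances are independent and inverse Wishart$(\nu+|S|,A_S)$.

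In case (S), the same statements hold given the signs, and $M$ is the average of the above expression over all sign changes.

Let $\psi=\lambda_{\min}(\Psi)$.

### 3.1 Properties of the marginal likelihood

**Lemma 5.**

* **(a)** *There is $\Lambda<\infty$ such that $m_n*\phi_{tI}\le e^{\Lambda tn}m_n$ for all $t>0$, and $\Delta m_n(x)\le2\Lambda\,Q[K\mid X=x]\,m_n(x)$.*
* **(b)** *The logarithm of each term of the sum (12) is $Cn$-Lipschitz on $\mathbb R^{nd}$. Hence so is $\log m_n$.*
* **(c)** $m(x_T)\,m(x_{T^c})\le Cn\binom n{|T|}m_n(x)$ *for every $T$.*
* **(d)** $m_n(x)\ge\prod_i(2+|x_i|)^{-C}$.
* **(e)** *Let $f_0$ be any density, symmetric in case (S). For every $\gamma>0$ there is a function $f_\flat\ge0$ with $\int(f_0-f_\flat)_+\le\gamma$ and $\Pi(f\ge f_\flat\text{ everywhere})>0$.*

*Proof.* In (a) and (b) it suffices to treat case (A), because the bounds on $M$ are preserved by averaging over signs.

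(a) The density of $G$ is
$$G(\mu,\Sigma)\propto\det(\Sigma)^{-(\nu+d+2)/2}\exp\Big\{-\tfrac12\operatorname{tr}\big(\Sigma^{-1}[\Psi+\lambda(\mu-\mu_0)(\mu-\mu_0)^\top]\big)\Big\}.$$
If $y_1,\dots,y_d$ are the eigenvalues of $(\Sigma+tI)^{-1}$, then
$$\frac{d}{dt}\log G(\mu,\Sigma+tI)\ge\frac12\sum_j\{\psi y_j^2-(\nu+d+2)y_j\}\ge-\frac{d(\nu+d+2)^2}{8\psi}=:-\Lambda .$$
Thus $G(\mu,\Sigma)\le e^{\Lambda t}G(\mu,\Sigma+tI)$.

Convolving $M$ with $\phi_{tI}$ in all its variables replaces $\Sigma$ by $\Sigma+tI$ in every kernel. A change of variables therefore gives $M*\phi_{tI}\le e^{\Lambda t}M$, whatever the size of the cluster. Since $M$ is bounded and smooth, letting $t\downarrow0$ gives $\Delta M\le2\Lambda M$. Distinct clusters involve disjoint variables, so both claims follow from (12).

(b) In Frobenius norm,
$$|\nabla\log M|=(\nu+k)\,\|\mathsf P\mathsf XA_S^{-1}\|\le(\nu+k)(\operatorname{tr}A_S^{-1})^{1/2}\le Ck .$$
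Sum over the clusters.

(c) Keep in (12) only the partitions in which no cluster meets both $T$ and $T^c$. With $k=|T|$, this gives
$$\alpha^{(n)}m_n(x)\ge\alpha^{(k)}\alpha^{(n-k)}m(x_T)m(x_{T^c}).$$
Now use $\alpha^{(j)}\asymp j!\,(j+1)^{\alpha-1}$ and $1\le(k+1)(n-k+1)/(n+1)\le n+1$.

(d) Keep only the partition according to the value of $j(i)=\lceil\log_2(2+|x_i|)\rceil\ge1$. Let $n_j$ be its cluster sizes. By the multinomial theorem, its prior probability is at least
$$C^{-n}\prod_jn_j!\,/\,n!\ \ge\ C^{-n}\prod_j2^{-jn_j}.$$
The set $\{|\mu|\le1,\ 4^jI\preceq\Sigma\preceq2\cdot4^jI\}$ has $G$-mass at least $2^{-Cj}$. On this set, $k_\vartheta(x)\ge2^{-Cj}$ for $|x|\le2^j$. Hence $m_n(x)\ge\prod_i2^{-Cj(i)}$, which proves the claim.

(e) We may assume $\gamma<1$. Choose a finite mixture $f_*=\sum_j p_jk_{\vartheta_j^*}$, with distinct $\vartheta_j^*$, such that $\|f_*-f_0\|_1\le\gamma/3$. Choose a ball $B$ with $\int_{B^c}f_*\le\gamma/3$. Put $f_\flat=(1-\gamma/3)f_*1_B$.

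There are disjoint neighbourhoods $O_j$ of the $\vartheta_j^*$ such that $k_\vartheta\ge(1-\gamma/6)k_{\vartheta_j^*}$ on $B$ for $\vartheta\in O_j$. Since $G$ has full support, there is positive probability that $F(O_j)\ge(1-\gamma/6)p_j$ for all $j$. On that event $f\ge f_\flat$. ∎

*Remark.* The argument in (a) applies well beyond (1). Suppose $f=F*\phi_{\sigma^2I}$, where $F$ has any prior and $\sigma^2$ is independent and inverse gamma. The same change of variables gives $\Delta m_n\le Cm_n$. So (H1) is automatic for every such location mixture.

### 3.2 From the prior model to the true distribution

For $f_\flat$ as in Lemma 5(e), we have $\prod_{i\notin T}f_\flat(x_i)\le Cm(x_{T^c})$. Suppose that $0\le f_i\le f_\flat+r_i$ with $r_i\ge0$. Expanding the product and applying Lemma 5(c) gives
$$\frac{\prod_if_i(x_i)}{m_n(x)}\le Cn\sum_T\binom n{|T|}\frac{\prod_{i\in T}r_i(x_i)}{m(x_T)}, \tag{13}$$
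where $C$ depends on $f_\flat$. We shall combine this with
$$\sum_T\binom n{|T|}u^{|T|}=\sum_k\binom nk^2u^k\le(1+\sqrt u)^{2n}. \tag{14}$$

Call a sequence of events $B_n$ in the prior model *negligible* if there are $c>0$ and $D\ge1$ such that
$$Q(B_n\mid X_T=x_T)\le D^{|T|+1}e^{-cn}\qquad\text{for all }n,\ T,\ x_T. \tag{15}$$

**Lemma 6.** *Let $f_0$ be any density, symmetric in case (S), and suppose (15) holds. Then there are $\gamma,C>0$ with the following property. If $R_1,\dots,R_n$ are independent, with densities satisfying $\|f_i-f_0\|_1\le\gamma$, then $E\,Q(B_n\mid X=R)\le Ce^{-cn/2}$.*

*Proof.* Choose $\gamma$ with $(1+\sqrt{2D\gamma})^2\le e^{c/4}$. Take $f_\flat$ from Lemma 5(e) and put $r_i=(f_i-f_\flat)_+$, so that $\int r_i\le2\gamma$.

Multiply (13) by $m_n(x)\,Q(B_n\mid X=x)$ and integrate. In the term indexed by $T$, integration over $x_{T^c}$ produces $Q(B_n\mid X_T=x_T)$. By (14) and (15), the total is at most $Cne^{-cn}(1+\sqrt{2D\gamma})^{2n}$. ∎

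### 3.3 Consistency of the predictive density

The next result needs no regularity or tail condition on $f_0$.

**Proposition 7.** *Let $f_0$ be any density, symmetric in case (S), and let $\delta>0$. There are $\gamma,c,C>0$ such that, whenever $R_1,\dots,R_n$ are independent with densities satisfying $\|f_i-f_0\|_1\le\gamma$,*
$$P\big(Q[K\mid X=R]>\delta n\ \text{ or }\ \|\hat p(\cdot\mid R)-f_0\|_1>\delta\big)\le Ce^{-cn}.$$

*Proof.* It suffices to prove the claim for $\delta<1$, with a fixed multiple of $\delta$ in the conclusion. Let $\Sigma_S$ be the covariance of cluster $S$, and put
$$K^*=\sum_S\lceil\operatorname{tr}\Sigma_S^{-1}\rceil\ge K,\qquad \hat f=\frac1n\sum_ik_{\vartheta_i}.$$
By the urn scheme,
$$\|\hat p(\cdot\mid x)-f_0\|_1\le Q\big[\|\hat f-f_0\|_1\mid X=x\big]+2\alpha/n. \tag{16}$$

*First, $\{K^*>\tau n\}$ is negligible for every $\tau>0$.* Condition on $X_T$, on the partition of $T$, and in case (S) on the signs. For a cluster $S$ of $T$ we have $A_S\succeq\psi I$. The Wishart moment generating function then gives
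$$Q\big[e^{(\psi/4)\operatorname{tr}\Sigma_S^{-1}}\mid\cdots\big]=\det\big(I-\tfrac\psi2A_S^{-1}\big)^{-(\nu+|S|)/2}\le2^{d(\nu+|S|)/2}.$$
Thus the clusters meeting $T$ contribute a factor of at most $D^{|T|}$ to the conditional mean of $e^{\psi K^*/4}$, for some constant $D$.

Run the urn through the remaining indices. At step $j$, it opens a new cluster with probability $\alpha/(\alpha+j-1)$, using a fresh parameter from $G$. These steps contribute a factor of at most $\prod_{j\le n}(1+C/j)\le Cn^C$. Markov's inequality now gives (15).

*Second, we cover the possible values of $\hat f$.* Fix a centred ball $B$ with $\int_{B^c}f_0\le\delta$. Constants in this paragraph may depend on $B$ and $\delta$.

A normal density with mass at least $\delta$ on $B$ has $\Sigma\preceq CI$ and $|\mu|\le C$. Any other normal density is within $\delta$ of zero in $L^1(B)$. On the convex set $\{\Sigma\succeq I/j\}$, the map $(\mu,\Sigma)\mapsto\phi_\Sigma(\cdot-\mu)$ is $Cj$-Lipschitz into $L^1$. So the kernels $k_\vartheta$ with $\operatorname{tr}\Sigma^{-1}\le j$ have a $\delta$-net in $L^1(B)$ whose size is polynomial in $j$, and hence at most $C^j$.

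There are at most $2^{\tau n}$ lists of positive integers with sum at most $\tau n$. The simplex of $K$ weights has an $\ell^1$ $\delta$-net of size at most $(3/\delta)^K$. Consequently, the values of $\hat f$ on $\{K^*\le\tau n\}$ have a nonrandom $2\delta$-net $\mathcal N$ in $L^1(B)$ with $|\mathcal N|\le C^{\tau n}$.

Fix $\tau\le\delta$ so small that $|\mathcal N|\le e^{n\delta^2/2}$. Let $\mathcal A$ consist of the sets $\{x\in B:f_0(x)>f'(x)\}$ for $f'\in\mathcal N$. On $\{K^*\le\tau n\}$,
$$\tfrac12\|\hat f-f_0\|_1=\int(f_0-\hat f)_+\le5\delta+\max_{A\in\mathcal A}\int_A(f_0-\hat f). \tag{17}$$

*Third, we compare both densities with the data.* Given the $\vartheta_i$ and $X_T$, the other $X_i$ are independent with densities $k_{\vartheta_i}$. Chernoff's bound with parameter $\delta$ gives
$$Q\Big(\max_{A\in\mathcal A}\Big\{\frac1n\sum_i1_A(X_i)-\int_A\hat f\Big\}>\delta\ \Big|\ X_T\Big)\le|\mathcal A|\,e^{\delta|T|-7n\delta^2/8}.$$
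So this event is also negligible. Let $B_n$ be its union with $\{K^*>\tau n\}$.

Take $\gamma\le\delta$ small enough for Lemma 6. By that lemma, Markov's inequality and Hoeffding's inequality, the two bounds
$$Q(B_n\mid X=R)\le\delta,\qquad \max_{A\in\mathcal A}\Big\{\int_Af_0-\frac1n\sum_i1_A(R_i)\Big\}\le2\delta$$
hold outside an event of probability at most $Ce^{-cn}$. When they hold, $Q[K\mid X=R]\le2\delta n$. Also, (16) and (17) give $\|\hat p(\cdot\mid R)-f_0\|_1\le18\delta+2\alpha/n$. ∎

### 3.4 Consistency for the regression coefficient

**Proposition 8.** *Let $f_0$ have finite Fisher information, and let $\pi'$ be a finite measure on $\mathbb R^p$. Suppose that $\pi'$ has bounded support, or that $E\log(2+|\varepsilon_1|)<\infty$. For each $\delta>0$ there is $c>0$ such that, with probability tending to one,*
$$\int_{|\beta|>\delta}m_n(R^\beta)\,\pi'(d\beta)\le e^{-cn}m_n(\varepsilon).$$

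*Proof.* **Tests.** For $|\beta|>\delta$, put $\zeta_i=z_i\beta/|\beta|$ and
$$t_\beta(x)=\frac1n\sum_i\zeta_i\cdot\arctan(x_i/|\beta|),$$
where $\arctan$ acts coordinatewise. For every density $f$ in the model, symmetry or centring gives
$$\sum_i\zeta_i\cdot\int\arctan(x/|\beta|)f(x)\,dx=0. \tag{18}$$

Each function $u\mapsto E\arctan(\varepsilon_{1j}/|\beta|-u)$ has derivative at most $-E\{1+(|\varepsilon_1|/\delta+L)^2\}^{-1}<0$ on $[-L,L]$. By (18) and the design condition, there is $c_1>0$ such that $E\,t_\beta(R^\beta)\le-2c_1$ for all $|\beta|>\delta$ and all large $n$.

Regard $t_\beta(R^\beta)$ as a function of $(1/|\beta|,\beta/|\beta|)$, which ranges over a bounded set. Its $i$th summand is bounded. It changes by at most $C\min\{1,r(1+|\varepsilon_i|)\}$ when the argument moves a distance $r$. A finite net and the law of large numbers therefore show that, with probability tending to one,
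$$R^\beta\in B_\beta:=\{x:t_\beta(x)\le-c_1\}\qquad\text{for all }|\beta|>\delta. \tag{19}$$

In the prior model, given $F$ and $X_T$, the other $X_i$ are i.i.d. with density $f$. By (18) and Chernoff's bound, the events $\{X\in B_\beta\}$ satisfy (15) with constants $c,D$ that do not depend on $\beta$. Fix these constants for the rest of the proof.

**A weight for the tails.** We construct $V\ge1$ with $E\log V(\varepsilon_1)<\infty$ such that, for every $T$ and every $\beta$ in the support of $\pi'$,
$$\int\prod_{i\in T}\frac{f_0(x_i)}{V(x_i)}\cdot\frac{m\big((x_i-z_i\beta)_{i\in T}\big)}{m(x_T)}\,dx_T\le1. \tag{20}$$

Partition $\mathbb R^d$ into unit cubes $U$, and let $\bar f$ equal $\int_Uf_0$ on $U$. Put $r=1+1/d$. On a cube of positive mass, Jensen's inequality, the bound $\log(1+y^r)\le ry$ and Sobolev's inequality give
$$\int_Uf_0\log_+\frac{f_0}{\bar f}\le d\,\bar f\log\Big(1+\frac{\|f_0\|_{L^r(U)}^r}{\bar f^{\,r}}\Big)\le C\|f_0\|_{L^r(U)}\le C\int_U(f_0+|\nabla f_0|).$$
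Summing over the cubes shows that $\log_+(f_0/\bar f)$ is $f_0$-integrable. Since $\bar f\le1$, so is $\log_+f_0$.

If the logarithmic moment is finite, take $V(x)=\max\{1,f_0(x)(2+|x|)^C\}$, with $C$ from Lemma 5(d). The integrand in (20) is then at most the probability density $m((x_i-z_i\beta)_{i\in T})$.

Suppose instead that $\pi'$ has bounded support. For any product $\mathbf U=\prod_{i\in T}U_i$ of unit cubes and any $x_T\in\mathbf U$, Lemma 5(a) gives
$$\int_{\mathbf U}m\big((y_i-z_i\beta)_{i\in T}\big)\,dy_T\le C^{|T|}(m*\phi_I)(x_T)\le C_1^{|T|}m(x_T)$$
for some $C_1\ge1$. Take $V=C_1\max\{1,f_0/\bar f\}$, with $0/0=0$. Then $\mathbf U$ contributes at most $\prod_{i\in T}\int_{U_i}f_0$ to (20). These contributions sum to one.

**Conclusion.** Fix $\gamma\in(0,1)$ with $(1+\sqrt{D\gamma})^2\le e^{c/4}$. For a function $f_\flat$ from Lemma 5(e), put
$$u=\min\{1,\ f_\flat/f_0+\gamma/V\}\quad\text{on }\{f_0>0\}.$$
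Then $0\le\log(1/u)\le\log(V/\gamma)$. With $\gamma$ fixed, $u(\varepsilon_1)\to1$ in probability as $\int(f_0-f_\flat)_+\to0$. By dominated convergence, we can choose $f_\flat$ so that $E\log(1/u(\varepsilon_1))<c/4$. Hence, with probability tending to one,
$$\prod_iu(\varepsilon_i)\ge e^{-cn/4}. \tag{21}$$

Apply (13) with $f_i=uf_0$ and $r_i=\gamma f_0/V$. Multiply by $m_n1_{B_\beta}$ evaluated at $(x_i-z_i\beta)_{i\le n}$. Integrate first over $x_{T^c}$ using (15), and then over $x_T$ using (20). With (14), this gives
$$E\Big[\prod_iu(\varepsilon_i)\,1_{B_\beta}(R^\beta)\frac{m_n(R^\beta)}{m_n(\varepsilon)}\Big]\le Cne^{-cn}\sum_T\binom n{|T|}(D\gamma)^{|T|}\le Cne^{-3cn/4}.$$
Integrate over $|\beta|>\delta$ with respect to $\pi'$, and apply Markov's inequality at level $e^{-cn/2}$. Together with (19) and (21), this proves the proposition with exponent $c/4$. ∎

## 4. Proof of Theorem 1

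By (12), every $m_n$ is positive and smooth. By Lemma 5(b), moving $\beta$ a distance at most $n^{-2}$ changes each term in the expansion of $m_n(R^\beta)$ by a factor $1+O(n^{-1/2})$. The same therefore holds for $m_n(R^\beta)$ and $Q[K\mid X=R^\beta]$. It also holds for $\hat p(y\mid R^\beta_{-i})$, uniformly in $y$ and $i$.

**Condition (H3).** Integrating over $|\beta|\le n^{-2}$ gives
$$\int m_n(R^\beta)\,\pi(d\beta)\ge cn^{-2p}m_n(\varepsilon).$$
Apply Proposition 8 with $\pi'=\pi$, or with $\pi'(d\beta)=(1+|\beta|)\pi(d\beta)$ if $\pi$ has a first moment. For every $\delta>0$ we obtain $\Pi(|\beta|>\delta\mid Y)=o_P(1)$. If $\pi$ has a first moment, we also obtain
$$\sqrt n\int_{|\beta|>\delta}|\beta|\,\Pi(d\beta\mid Y)=o_P(1).$$
By a diagonal argument, these statements remain true with $\delta$ replaced by some $\eta_n\to0$. We may take $\eta_n\ge n^{-1/4}$. This proves (H3) and, when $\pi$ has a first moment, the additional assumption of Theorem 2.

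**Conditions (H1) and (H2).** For fixed $\beta$, the residuals $R_i^\beta$ are independent with densities $f_0(\cdot+z_i\beta)$. These densities tend to $f_0$ in $L^1$, uniformly in $i$ and in $|\beta|\le\eta_n$.

Take an $n^{-2}$-net of this ball with $O(n^{2p})$ points. At each point of the net, apply Proposition 7 to $R^\beta$ and to every $R^\beta_{-i}$. The failure probabilities are exponentially small. A union bound and the first paragraph of this section therefore give
$$\sup_{|\beta|\le\eta_n}\frac{Q[K\mid X=R^\beta]}{n}=o_P(1),\qquad \max_i\sup_{|\beta|\le\eta_n}\|\hat p(\cdot\mid R^\beta_{-i})-f_0\|_1=o_P(1).$$
The first statement, the bound $K\le n$ and Lemma 5(a) give (H1). The second gives (H2), because the $L^1$ distance between densities is at most 2.

Theorem 2 now yields (2) and (3). ∎
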